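\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\esslim}{\operatornamewithlimits{ess\,lim}}
\newcommand{\esslimsup}{\operatornamewithlimits{ess\,limsup}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}

\title{On the asymptotic form of periodic entropy solutions to hyperbolic systems of two conservation laws}
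\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We describe the long time behavior of bounded space-periodic entropy solutions to a strictly hyperbolic system of two conservation laws, with no assumption on the nonlinearity of the characteristic fields. Such a solution is asymptotically compact in $L^1$, and all its limits are non-dissipative two-phase waves $v(x-c_1t,x-c_2t)$ with the same speeds. In particular, the solution is asymptotically periodic in time in a moving frame. For an open and dense set of systems, Tartar's equation has only Dirac solutions and all periodic entropy solutions decay. Examples show that two phases can persist without linear degeneracy, and that the limit profile need not be unique.
\end{abstract}

\section{Introduction}\label{sec1}
This paper deals with a system of two conservation laws
\begin{equation}\label{sys}
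U_t+F(U)_x=0,\qquad (t,x)\in\Pi=\R_+\times\R .
\end{equation}
The flux $F$ is smooth ($C^\infty$) in an open set $\Omega\subset\R^2$, and $DF$ has real eigenvalues $\lambda_1<\lambda_2$. We suppose that the Riemann invariants $w,z$ are smooth coordinates in $\Omega$. They are labeled so that entropy pairs $E=(\eta,q)$ are the solutions of
\begin{equation}\label{pair}
q_w=\lambda_1\eta_w,\qquad q_z=\lambda_2\eta_z .
\end{equation}
We also suppose that there is an entropy $e(U)$ with $D^2e>0$. Both assumptions hold in a neighborhood of any state, see \cite{Lax}. Nothing is required of the derivatives $\partial_w\lambda_1$, $\partial_z\lambda_2$, which measure the nonlinearity of the two fields.

Fix a compact convex set $K\subset\Omega$, and normalize $w,z$ so that they map $K$ into the interior of $Q=[0,1]^2$. If the speeds are not defined on the whole of $Q$, we extend them from a neighborhood of the image of $K$ to smooth functions $\lambda_1<\lambda_2$ on $Q$. Any extension will do.

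\begin{definition}\label{def1}
A measurable function $U:\Pi\to K$ is an entropy solution (e.s.) of (\ref{sys}) if
\begin{equation}\label{entr}
\mu_E\doteq\eta(U)_t+q(U)_x\le0\quad\mbox{in }\D'(\Pi)
\end{equation}
for every entropy pair that is smooth near $K$ and has $\eta$ convex on $K$. A measurable function $V:\R^2\to K$ is a non-dissipative solution if $\eta(V)_t+q(V)_x=0$ in $\D'(\R^2)$ for all entropy pairs smooth near $K$.
\end{definition}

Linear entropies show that an e.s.\ is a weak solution. We always take its representative that is weakly continuous in $t\ge0$. By a periodic solution we mean one with period $1$ in $x$, and we write $\T=\R/\Z$. The mean $I=\int_\T U(t,x)dx$ of a periodic e.s.\ does not depend on $t$. Our main result is the following.

\begin{theorem}\label{thM}
Let $U$ be a periodic e.s.\ of (\ref{sys}). There exist speeds $c_1\ne c_2$ and a rectangle $R=[w^-,w^+]\times[z^-,z^+]$ with the following property. Every sequence $t_k\to+\infty$ has a subsequence along which
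\begin{equation}\label{conv}
U(t_k+t,\cdot)\to V(t,\cdot)\ \mbox{ in }L^1(\T),\ \mbox{ locally uniformly in }t\in\R,
\end{equation}
where $V$ is a non-dissipative solution of the form
\begin{equation}\label{wave}
V(t,x)=v(x-c_1t,x-c_2t),\qquad v\in L^\infty(\T^2,\R^2),
\end{equation}
and $R$ is the smallest rectangle containing the essential range of $(w,z)(V)$. In particular, with $T=1/|c_2-c_1|$,
\begin{equation}\label{per}
\lim_{t\to+\infty}\int_\T|U(t+T,x+c_1T)-U(t,x)|dx=0 .
\end{equation}
Moreover:
\begin{itemize}
\item[(i)] If $R$ is a point, then $U$ decays: $U(t,\cdot)\to I$ in $L^1(\T)$.
\item[(ii)] If $w^-<w^+$ and $z^-=z^+$, then $V$ is a traveling wave $v(x-c_1t)$ and $\lambda_1\equiv c_1$ on $R$. The same holds with the two fields interchanged.
\item[(iii)] If $w^-<w^+$ and $z^-<z^+$, then $\partial_w\lambda_1$ has a zero on each of the sides $w=w^\pm$ of $R$, and $\partial_z\lambda_2$ has a zero on each of the sides $z=z^\pm$.
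\end{itemize}
\end{theorem}

For a scalar equation with arbitrary continuous flux and degenerate diffusion, Panov \cite{Pa1} proved that a periodic e.s.\ converges to a traveling wave, on whose range the equation is linear. The precise condition for decay in several space variables is in \cite{Pa2}.

For systems, the classical results rely on nonlinearity. Glimm and Lax \cite{GL} proved decay of small periodic solutions when both fields are genuinely nonlinear; see also \cite{Daf}. Chen and Frid \cite{CF} derived decay of bounded e.s.\ from compactness of the set of solutions. Compactness was established by DiPerna \cite{Di} for genuinely nonlinear systems and for elasticity with one inflection point, and the latter case was extended in \cite{Gr,CLL}. Oscillations in linearly degenerate fields were studied in \cite{Se,Ra}. On the other hand, Greenberg and Rascle \cite{GR} found special stress laws for which the equations of elasticity have solutions periodic in both $x$ and $t$; see also \cite{GP,Pe}. To our knowledge, the behavior of periodic solutions of a general system has not been described before. Theorem~\ref{thM} shows that doubly periodic waves, traveling waves included, are the only obstruction to decay.

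\begin{corollary}\label{cor1}
All periodic e.s.\ with values in $K$ decay if and only if every non-dissipative solution of the form (\ref{wave}) with values in $K$ is constant.
\end{corollary}

Our second result is that this obstruction is exceptional. Put $E\wedge E'=\eta q'-\eta'q$. Tartar's equation for a probability measure $\nu$ on $Q$ is
\begin{equation}\label{tar}
\langle\nu,E\wedge E'\rangle=\langle\nu,E\rangle\wedge\langle\nu,E'\rangle\quad\mbox{for all smooth entropy pairs }E,E'\mbox{ on }Q.
\end{equation}
It depends on the system only through the speeds. Let $\Lambda$ be the set of all $(\lambda_1,\lambda_2)\in C^\infty(Q,\R^2)$ with $\lambda_1<\lambda_2$, endowed with the $C^\infty$ topology.

\begin{theorem}\label{thG}
For all speeds in an open and dense subset of $\Lambda$, every solution of (\ref{tar}) is a Dirac mass, and every periodic e.s.\ of a system with these speeds decays.
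\end{theorem}

Genuinely nonlinear systems are not dense in $\Lambda$, since a change of sign of $\partial_w\lambda_1$ survives small perturbations. If a sequence with values in $K$ has all its entropy productions precompact in $H^{-1}_{loc}$, then its Young measures satisfy (\ref{tar}) almost everywhere \cite{Ta}. For the systems of Theorem~\ref{thG} such a sequence is therefore precompact in $L^1_{loc}$. Thus DiPerna's compactness theorem holds for an open and dense set of systems.

At the end of the paper we show that two features of the scalar theory fail for systems. Case (iii) occurs for an analytic system with no linearly degenerate arc. In case (ii) the limit profile may be non-unique even up to translation, so the subsequences in Theorem~\ref{thM} cannot be dispensed with. We also show that the profile is unique up to translation when one field is linearly degenerate and the other is genuinely nonlinear. As in \cite{Di,CF}, boundedness of the solution is an assumption throughout.

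The scaling method of \cite{CF,Pa1} does not apply to Theorem~\ref{thM}, because the set of e.s.\ need not be compact and there is no comparison principle. We use instead the fact that entropies supported in $\{w>\xi\}$ and in $\{w<\xi\}$ behave like two fluids on a line, which cannot pass through each other. This gives compactness of each single orbit. It also gives a substitute for characteristics, with which Riemann's method can be applied to merely measurable non-dissipative solutions.

\section{Preliminaries}\label{sec2}
From now on a \emph{pair} is a smooth solution $E=(\eta,q)$ of (\ref{pair}) on $Q$. We write $E(U)$ for $E(w(U),z(U))$. Every statement about the first field has a counterpart for the second one, which we use without comment.

If $U$ is a periodic e.s., then $\mu_E$ is a finite measure on $\R_+\times\T$ for every pair $E$. Indeed, the production $\mu_e$ of the entropy $e$ is a nonpositive measure of total variation at most $\max_Ke-\min_Ke$. For large $C$ the functions $Ce\pm\eta$ are convex on $K$, so $|\mu_E|\le C|\mu_e|$.

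We need a representation of entropies with one-sided support. Such entropies go back to Serre \cite{Se}; see also \cite{PT}. In terms of $\chi=q-\lambda_1\eta$, system (\ref{pair}) reads
\begin{equation}\label{chi}
\chi_w=-(\partial_w\lambda_1)\eta,\qquad (\eta/g)_z=\varkappa\chi_z,
\end{equation}
where
$$
g=\exp\int_0^z\frac{\partial_z\lambda_1}{\lambda_2-\lambda_1}dz',\qquad \varkappa=\frac1{g(\lambda_2-\lambda_1)} .
$$
The second equation means that $\eta(w,\cdot)=f(w)g(w,\cdot)+L_w\chi(w,\cdot)$, where $f(w)=\eta(w,0)$ and
$$
L_w\phi=g\Bigl(\varkappa\phi\big|_0^z-\int_0^z\varkappa_z\phi\,dz'\Bigr).
$$
The operator $L_w$ is bounded in each space $C^n[0,1]$, $n\ge0$, and is smooth in $w$. The first equation becomes a linear ordinary differential equation in these spaces:
\begin{equation}\label{ode}
\chi_w=-A_w\chi-f(w)B_1(w),\qquad A_w=(\partial_w\lambda_1)L_w,\quad B_1(w)=(g\,\partial_w\lambda_1)(w,\cdot).
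\end{equation}
Thus, for any $\xi\in[0,1]$, a pair is uniquely determined by the smooth functions $f$ and $\chi(\xi,\cdot)$, which are arbitrary. Let $S_\xi\phi$ be the pair with $f=0$, $\chi(\xi,\cdot)=\phi$. Then
\begin{equation}\label{S}
S_\xi1=(0,1),\qquad \|S_\xi\phi\|_\infty\le C\|\phi\|_\infty .
\end{equation}
Here and in (\ref{pos}) below, the constant is locally bounded with respect to the $C^1$ topology on $\Lambda$.

Let $\cN_1(\xi)$ be the space of pairs with $q=\lambda_1\eta$ on the line $w=\xi$, and $\cN_2(\zeta)$ the space of pairs with $q=\lambda_2\eta$ on the line $z=\zeta$.

\begin{lemma}\label{lem1}
(a) The space $\cN_1(\xi)$ consists of the pairs
\begin{equation}\label{rep}
E[f,\xi]=f(w)\,g\cdot(1,\lambda_1)-\int_\xi^wf(y)k(y,w,z)dy,\qquad f\in C^\infty[0,1],
\end{equation}
where $k(y,\cdot,\cdot)=S_yB_1(y)$ is a smooth kernel.

(b) For any $\xi,\zeta$, every pair belongs to $\cN_1(\xi)+\cN_2(\zeta)$.

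(c) Define $B_{n+1}(w)=B_n'(w)+A_wB_n(w)$. Then $\partial_\xi^nE[1,\xi]=S_\xi B_n(\xi)$ for $n\ge1$.
\end{lemma}

\begin{proof}
Part (a) is Duhamel's formula for (\ref{ode}). To prove (b), take a pair $E$ and require that $q-\lambda_2\eta$ be the same for $E$ and $E[f,\xi]$ on the line $z=\zeta$. Since $g(\lambda_1-\lambda_2)\ne0$, this is a Volterra equation of the second kind for $f$. It has a smooth solution, and then $E-E[f,\xi]\in\cN_2(\zeta)$. Part (c) follows from (\ref{rep}) and the identity $\partial_\xi(S_\xi\phi)=S_\xi A_\xi\phi$.
\end{proof}

We shall also use (\ref{rep}) for piecewise smooth $f$, with arbitrary values at the break points. Linear combinations of such $E[f,\xi]$ and of their counterparts for the second field are called \emph{generalized pairs}. They are bounded pointwise limits of pairs. We call $E$ \emph{positive} if $\eta\ge0$ and $|q|\le C\eta$ for some $C$. Two positive pairs are \emph{disjoint} if $\eta\eta'\equiv0$; in that case $E\wedge E'\equiv0$.

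Fix $N>0$ such that $\|k\|_\infty/N\le\frac12\min g$. Let $f\ge0$ vanish on one side of $\xi$, and let $e^{-N|w-\xi|}f$ be nondecreasing in $|w-\xi|$ on the other side. The integral in (\ref{rep}) is then bounded by $gf/2$, and hence
\begin{equation}\label{pos}
\tfrac12gf\le\eta\le\tfrac32gf,\qquad |q|\le C\eta .
\end{equation}
The choice $f=\exp(N|w-\xi|-|w-\xi|^{-1})$ for $\pm(w-\xi)>0$, $f=0$ elsewhere, gives smooth positive pairs $E_\xi^\pm$ such that $\eta^\pm_\xi>0$ exactly where $\pm(w-\xi)>0$.

The next lemma is the source of compactness. It uses a functional with doubled space variable, in the spirit of the compactness criterion of Bresch and Jabin \cite{BJ}. Here the distance between two points is measured by the mass lying between them, which makes the estimate uniform in the scale $\delta$.

\begin{lemma}\label{lem2}
Let $\rho_i,j_i\in L^\infty(\R_+\times\T)$, $i=1,2$, satisfy $\rho_i\ge0$, $\rho_1\rho_2=0$ and $\rho_1j_2=\rho_2j_1$. Suppose that $\mu_i=\partial_t\rho_i+\partial_xj_i$ are finite measures on $\R_+\times\T$. Then
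$$
\lim_{\delta\to0}\esslimsup_{t\to+\infty}\frac1\delta\int_0^\delta\!\!\int_\T\rho_1(t,x)\rho_2(t,x+h)dxdh=0 .
$$
\end{lemma}

\begin{proof}
Put $\rho=\rho_1+\rho_2$, $j=j_1+j_2$. We may assume $\rho\le1$. Define
$$
G(t,x)=\frac1\delta\int_{-\infty}^x\rho_1(t,y)\exp\Bigl(-\frac1\delta\int_y^x\rho(t,y')dy'\Bigr)dy,\qquad D_\delta(t)=\int_\T\rho_2G\,dx .
$$
The function $G$ is periodic, $0\le G\le1$, and $\delta G_x=\rho_1-\rho G$. The expression in the statement does not exceed $3D_\delta(t)$.

We first compute $D_\delta'$ for arbitrary smooth fields with $\rho_i\ge0$, $\rho>0$. Let $\omega=\rho_2j_1-\rho_1j_2$ and $Z=\delta G_t+j_1-jG$. The equation for $G$ gives
$$
\delta(\rho G_t+jG_x)=\rho Z-\omega,\qquad \delta(\rho_2G_t+j_2G_x)=\rho_2Z-(1-G)\omega .
$$
Differentiating the equation for $G$ in $t$ and using the first identity, we find
$$
Z_x+\rho Z/\delta=(1-G)\mu_1-G\mu_2+\omega/\delta .
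$$
We multiply by $\sign Z$ and integrate over $\T$ to get
$$
\frac1\delta\int_\T\rho|Z|dx\le\int_\T(|\mu_1|+|\mu_2|+|\omega|/\delta)dx.
$$
Since $D_\delta'=\int_\T(\mu_2G+\rho_2G_t+j_2G_x)dx$, the second identity yields
\begin{equation}\label{Dp}
|D_\delta'|\le2\int_\T(|\mu_1|+|\mu_2|+|\omega|/\delta)dx .
\end{equation}

Now mollify the given fields in $(t,x)$ at scale $\eps$, add $\eps$ to $\rho_2$, and apply (\ref{Dp}). As $\eps\to0$, the corresponding $\omega$ tends to zero in $L^1_{loc}$. Along a subsequence the densities converge in $L^1(\T)$ for a.e.\ $t$. For such $t$ the values $D_\delta(t)$ converge too: this follows from dominated convergence if $\int_\T\rho\,dx>0$, and from $D_\delta\le\int_\T\rho_2dx$ otherwise. Hence, for all $\delta$ and all $s<t$ in a set of full measure,
\begin{equation}\label{Dst}
D_\delta(t)\le D_\delta(s)+2(|\mu_1|+|\mu_2|)([s,+\infty)\times\T).
\end{equation}

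Fix $s$, and let $x$ be a Lebesgue point of both $\rho_i(s,\cdot)$ with $\rho_2(s,x)>0=\rho_1(s,x)$. By periodicity there is $a>0$ such that $\int_y^x\rho\,dy'\ge a(x-y)$ for all $y<x$. Therefore
$$
G(s,x)\le\frac1\delta\int_{-\infty}^x\rho_1(s,y)e^{-a(x-y)/\delta}dy\to0\quad\mbox{as }\delta\to0 .
$$
Thus $D_\delta(s)\to0$ for a.e.\ $s$. It remains to let $t\to+\infty$, then $\delta\to0$, and then $s\to+\infty$ in (\ref{Dst}).
\end{proof}

\section{Main results}\label{sec3}

\begin{proposition}\label{pro1}
Let $U$ be a periodic e.s. Every sequence $t_k\to+\infty$ has a subsequence for which (\ref{conv}) holds with a periodic non-dissipative solution $V\in C(\R,L^1(\T))$. The numbers
$$
m(E)=\int_\T\eta(V(t,x))dx,
$$
where $E$ is a pair, depend neither on $t$ nor on the sequence. The smallest rectangle $R=[w^-,w^+]\times[z^-,z^+]$ containing the essential range of $(w,z)(V)$ does not depend on the sequence either.
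\end{proposition}

\begin{proof}
Let $n\in\N$. If $|w-w'|\ge3/n$, then some $\xi\in n^{-1}\Z$ lies between $w$ and $w'$ at distance at least $1/n$ from both. So for any $U_1,U_2\in K$
$$
|w(U_1)-w(U_2)|\le\frac3n+C_n\sum_{\xi\in n^{-1}\Z\cap[0,1]}\bigl(\eta_\xi^+(U_1)\eta_\xi^-(U_2)+\eta_\xi^-(U_1)\eta_\xi^+(U_2)\bigr).
$$
We take $U_1=U(t,x)$, $U_2=U(t,x+h)$, apply Lemma~\ref{lem2} to the fields $E_\xi^\pm(U)$ in both orders, and let $n\to\infty$. We do the same for $z$. For $U^\delta(t,x)=\delta^{-1}\int_0^\delta U(t,x+h)dh$ this gives
\begin{equation}\label{mod}
\lim_{\delta\to0}\limsup_{t\to+\infty}\|U(t,\cdot)-U^\delta(t,\cdot)\|_{L^1(\T)}=0 .
\end{equation}
No null set of times has to be removed, since the norm is weakly lower semicontinuous. By (\ref{sys}), each $U^\delta$ is Lipschitz continuous in $(t,x)$. The Arzel\`a--Ascoli theorem, a diagonal argument and (\ref{mod}) now give (\ref{conv}) with $V\in C(\R,L^1(\T))$.

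The entropy productions of $U$ are finite measures. Hence $V$ is non-dissipative, and $\esslim_{t\to+\infty}\int_\T\eta(U)dx$ exists and equals $m(E)$. Finally, $m$ determines $R$, because $m(E_\xi^+)>0$ if and only if $\xi<w^+$, and similarly for the other sides.
\end{proof}

We now fix a periodic non-dissipative solution $V$, with $m$ and $R$ as above. By dominated convergence $\eta(V)_t+q(V)_x=0$ for all generalized pairs. So each of them has a Lipschitz potential $P_E$ on $\R^2$:
$$
\partial_xP_E=\eta(V),\qquad\partial_tP_E=-q(V),\qquad P_E(0,0)=0 .
$$
We have $P_E(t,x+1)=P_E(t,x)+m(E)$, where $m(E)$ again denotes the mean of $\eta(V)$. The map $E\mapsto P_E$ is linear and commutes with integration in a parameter. It takes bounded pointwise convergence to locally uniform convergence.

\begin{lemma}\label{lem3}
If $E,E'$ are disjoint positive generalized pairs, then for all $p,p_1\in\R^2$
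$$
(P_E(p)-P_E(p_1))(P_{E'}(p)-P_{E'}(p_1))\ge0 .
$$
\end{lemma}

\begin{proof}
We may assume $p_1=(0,0)$. If $m(E)=0$, then $E(V)=0$ a.e.\ and $P_E\equiv0$. So let $m(E),m(E')>0$. Both potentials are nondecreasing in $x$ and tend to $\pm\infty$ as $x\to\pm\infty$, locally uniformly in $t$. Put
$$
a=\min(1,\max(0,P_E)),\qquad b=\min(1,\max(0,-P_{E'})).
$$
The gradient of $b$ has bounded support on every bounded time interval. Since $E\wedge E'=0$, we have $a_tb_x-a_xb_t=0$ a.e. By mollification it follows that $\int_\R ab_xdx$ is the same for all $t$. At $t=0$ this integral vanishes, because $a=0$ for $x\le0$ and $b=0$ for $x\ge0$.

Suppose that $P_E(t,x)>0>P_{E'}(t,x)$ at some point. On $[x,+\infty)$ we have $a(t,\cdot)\ge a(t,x)>0$, while $b(t,\cdot)$ decreases from a positive value to zero. As $ab_x\le0$ a.e., the integral is negative, a contradiction. The opposite signs are excluded by symmetry.
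\end{proof}

Let $E_\xi^>$, $E_\xi^=$, $E_\xi^<$ be the generalized pairs $E[f,\xi]$ in which $f$ is $e^{N|w-\xi|}$ times the indicator function of $\{w>\xi\}$, $\{w=\xi\}$, $\{w<\xi\}$, respectively. They are positive. Each vanishes off the corresponding set, and on this set its entropy is at least $\frac12\min g$. We also put $E^\ge_\xi=E^>_\xi+E^=_\xi$ and $E^\le_\xi=E^<_\xi+E^=_\xi$.

\begin{lemma}\label{lem4}
Assume that $w^-<w^+$ and $z^-<z^+$. There are numbers $c_1\ne c_2$, depending only on the functional $m$, such that
\begin{equation}\label{ph}
P_E(t,x)=m(E)(x-c_1t)+O(1)\quad\mbox{on }\R^2
\end{equation}
for all generalized pairs $E=E[f,\xi]$ with $\xi\in[w^-,w^+]$. The same holds for the second field with the speed $c_2$.
\end{lemma}

\begin{proof}
Let $E,E'$ be disjoint and positive, with $m(E)>0$ and $P_E(t,x)=0$. Then $P_E(t,x-1)<0<P_E(t,x+1)$. By Lemma~\ref{lem3}, $P_{E'}(t,\cdot)$ has a zero in $[x-1,x+1]$.

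Fix $\xi_0\in(w^-,w^+)$, and let $\gamma_1(t)$ be a zero of the potential of $E^>_{\xi_0}$ at time $t$. For $\xi\in(w^-,w^+)$ consider the chain
$$
E^>_{\xi_0},\quad E^<_{\min(\xi,\xi_0)},\quad E^>_\xi,\quad E^<_\xi .
$$
Its members have positive means, and neighbors are disjoint. Let $E$ be positive and vanish either on $\{w>\xi\}$ or on $\{w\le\xi\}$. Then $E$ is disjoint from one of the last two members, so $P_E(t,\cdot)$ has a zero within distance $4$ of $\gamma_1(t)$. Hence $|P_E-m(E)(x-\gamma_1(t))|\le5m(E)$.

Any $E=E[f,\xi]$ is the sum of $E[f1_{w>\xi},\xi]$ and $E[f1_{w\le\xi},\xi]$. These become positive after adding $C\sup|f|\,E^>_\xi$ and $C\sup|f|\,E^\le_\xi$, respectively. Therefore
$$
|P_E-m(E)(x-\gamma_1(t))|\le C\sup|f|,
$$
with $C$ independent of $\xi$. By continuity in $\xi$ the bound extends to $\xi=w^\pm$. The second field gives a function $\gamma_2(t)$ in the same way.

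The constant pairs $(1,0)$ and $(0,-1)$ have potentials $x$ and $t$, and means $1$ and $0$. We decompose them by Lemma~\ref{lem1}(b) at the center $(\xi,\zeta)$ of $R$. Let $a$ and $b$ be the values of $m$ on their components in $\cN_1(\xi)$. Then
$$
x=a(x-\gamma_1)+(1-a)(x-\gamma_2)+O(1),\qquad t=b(\gamma_2-\gamma_1)+O(1).
$$
So $b\ne0$, and $\gamma_i(t)=c_it+O(1)$ with $c_1=(a-1)/b$, $c_2=a/b$.
\end{proof}

For a smooth solution, $w$ has a constant value $\xi$ on each characteristic of the first field, and $P_E$ is constant on this characteristic for all $E\in\cN_1(\xi)$. The next lemma retains this property for measurable solutions.

\begin{lemma}\label{lem5}
Under the assumptions of Lemma~\ref{lem4}, for every $p_1\in\R^2$ there is a continuous function $\vartheta_1$ on $\R^2$ such that:

(a) $\pm\vartheta_1(t,x)>0$ whenever $\pm(x-c_1t)$ is large enough;

(b) if $\vartheta_1(p)=0$, then there is $\xi\in[w^-,w^+]$ such that $P_E(p)=P_E(p_1)$ for all $E\in\cN_1(\xi)$.
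\end{lemma}

\begin{proof}
Write $\Delta_p(E)=P_E(p)-P_E(p_1)$ and introduce the open sets
$$
O^\pm=\{\,p:\ \pm\Delta_p(E_\xi^\ge)>0\ \mbox{ and }\ \pm\Delta_p(E_\xi^\le)>0\ \mbox{ for some }\xi\,\}.
$$
They do not intersect. Indeed, a common point would have two different thresholds $\xi<\xi'$, and $\Delta_p$ would take opposite signs on the disjoint pairs $E^\le_\xi$, $E^\ge_{\xi'}$, contrary to Lemma~\ref{lem3}. We set
$$
\vartheta_1(p)=\dist(p,\R^2\setminus O^+)-\dist(p,\R^2\setminus O^-).
$$
Property (a) follows from (\ref{ph}) with a fixed $\xi\in(w^-,w^+)$.

Let $\vartheta_1(p)=0$, that is, $p\notin O^+\cup O^-$. The function $y\mapsto\Delta_p(E^>_y)$ is right continuous and vanishes for $y\ge w^+$. The function $y\mapsto\Delta_p(E^<_y)$ is left continuous and vanishes for $y\le w^-$. Let $\xi$ be the least number in $[w^-,w^+]$ such that $\Delta_p(E^>_y)=0$ for all $y\ge\xi$.

Suppose that $\Delta_p(E^<_y)\ne0$ for some $y<\xi$, say $\Delta_p(E^<_y)>0$. Then $y>w^-$, and by the choice of $\xi$ there is $y'\in[y,\xi)$ with $\Delta_p(E^>_{y'})\ne0$. By Lemma~\ref{lem3} this number is positive. For small $\eps>0$ the pairs $E^=_{y'}$ and $E^<_{y'}-\eps E^<_y$ are positive and disjoint from $E^>_{y'}$, so $\Delta_p$ is nonnegative on them. It follows that $\Delta_p(E^\ge_{y'})>0$ and $\Delta_p(E^\le_{y'})>0$, that is, $p\in O^+$. This is a contradiction.

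Thus $\Delta_p(E^<_y)=0$ for all $y\le\xi$. Now $\Delta_p(E^\ge_\xi)=\Delta_p(E^\le_\xi)=\Delta_p(E^=_\xi)$, and this number is zero because $p\notin O^+\cup O^-$. For smooth $f$ we have
$$
E[f1_{w>\xi},\xi]=f(\xi)E^>_\xi+\int_\xi^1(f'(y)-Nf(y))E^>_y\,dy .
$$
Similarly, $E[f1_{w<\xi},\xi]$ is a superposition of the pairs $E^<_y$ with $y\le\xi$, and $E[f1_{w=\xi},\xi]=f(\xi)E^=_\xi$. Hence $\Delta_p(E[f,\xi])=0$, which is (b).
\end{proof}

\begin{proposition}\label{pro2}
If $w^-<w^+$ and $z^-<z^+$, then $V$ has the form (\ref{wave}) with the speeds of Lemma~\ref{lem4}.
\end{proposition}

\begin{proof}
We use the coordinates $y_i=x-c_it$. By Lemmas~\ref{lem1}(b) and~\ref{lem4}, every pair satisfies
$$
P_E=\ell_1(E)y_1+\ell_2(E)y_2+O(1).
$$
The coefficients $\ell_i(E)$ are uniquely determined and linear in $E$. For \emph{all} $(\xi,\zeta)\in R$ we have $\ell_1=m$ on $\cN_1(\xi)$ and $\ell_1=0$ on $\cN_2(\zeta)$.

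Take any point $p_0=(t_0,x_0)$. Let $\vartheta_1$ be the function of Lemma~\ref{lem5} for the point $(t_0,x_0+1)$, and let $\vartheta_2$ be its counterpart for the second field and the point $p_0$. On a large square $|y_1|,|y_2|\le M$ we have $\pm\vartheta_i>0$ on the sides $y_i=\pm M$. By the Poincar\'e--Miranda theorem, $\vartheta_1$ and $\vartheta_2$ have a common zero $p$. So there is $(\xi,\zeta)\in R$ such that
$$
P_E(p)=P_E(p_0)+m(E)\ \mbox{ on }\cN_1(\xi),\qquad P_E(p)=P_E(p_0)\ \mbox{ on }\cN_2(\zeta).
$$
In both cases the equality reads
\begin{equation}\label{shift}
P_E(p)=P_E(p_0)+\ell_1(E).
\end{equation}
By Lemma~\ref{lem1}(b) it holds for all pairs. The constant pairs $(1,c_i)$ have potentials $y_i$, and for them (\ref{shift}) gives $y_1(p)=y_1(p_0)+1$, $y_2(p)=y_2(p_0)$.

Since $p_0$ is arbitrary, the gradient of every $P_E$ is invariant under the shift $(y_1,y_2)\mapsto(y_1+1,y_2)$. So is $V$, because the entropies $\eta^+_\xi$ with rational $\xi$ and their counterparts separate the points of $Q$. Periodicity in $x$ is invariance under $(y_1,y_2)\mapsto(y_1+1,y_2+1)$. These two shifts generate $\Z^2$.
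\end{proof}

\begin{proposition}\label{pro3}
If $w^-<w^+$ and $z^-=z^+$, then $\lambda_1$ has a constant value $c_1$ on $R$, and $V=v(x-c_1t)$.
\end{proposition}

\begin{proof}
Solving a Volterra equation in (\ref{rep}), we can make $\eta(\cdot,z^+)$ equal to any smooth function. Let it approximate $1_{w>\xi}$ by nondecreasing functions, and use $q_w=\lambda_1\eta_w$. In the limit,
$$
(\partial_t+\lambda_1(\xi,z^+)\partial_x)1_{w(V)>\xi}=0 .
$$
So the set $\{w(V)>\xi\}$ rotates on $\T$ with speed $\lambda_1(\xi,z^+)$. For $w^-<\xi'<\xi<w^+$ the sets $\{w(V)>\xi\}$ and $\{w(V)\le\xi'\}$ have positive measure and never overlap. By Fubini's theorem this is possible only if their speeds are equal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thM}]
Proposition~\ref{pro1} gives (\ref{conv}), with $m$ and $R$ common to all limits. If $R$ is a point, then $V$ is constant, and $V=I$ by conservation of the mean. This proves (i). Proposition~\ref{pro3} gives (ii). In these two cases the speeds that do not occur in $V$ are chosen arbitrarily, subject to $c_1\ne c_2$. In the remaining case (\ref{wave}) is Proposition~\ref{pro2}, and the speeds depend only on $m$. Every limit satisfies $V(T,\cdot+c_1T)=V(0,\cdot)$, which implies (\ref{per}).

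Let $\nu$ be the distribution of $(w,z)(v)$ on $\T^2$. The function $(E\wedge E')(V)$ is the Jacobian of the map $(P_E,P_{E'})$, which is the sum of a linear map and a doubly periodic Lipschitz map. The mean of this Jacobian equals the Jacobian of the linear part. Hence $\nu$ satisfies (\ref{tar}), even for generalized pairs.

Statement (iii) now follows by a variant of DiPerna's argument \cite{Di}. Let $\xi=w^+-\eps>w^-$, $E=E[1_{w>\xi},\xi]$ and $E'=E[1,w^+]$. By (\ref{ph}), both $\langle\nu,E\rangle$ and $\langle\nu,E'\rangle$ are multiples of $(1,c_1)$, so $\langle\nu,E\wedge E'\rangle=0$. On the other hand, (\ref{chi}) and (\ref{rep}) show that on $R$
$$
E\wedge E'=\eta\chi'-\eta'\chi=\eps\,(g^2\partial_w\lambda_1+O(\eps))1_{w>\xi}.
$$
Since $\nu\{w>\xi\}>0$ for every $\eps$, the function $\partial_w\lambda_1$ must vanish somewhere on the side $w=w^+$. The other sides are treated alike.
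\end{proof}

Corollary~\ref{cor1} follows at once, since a nonconstant non-dissipative wave (\ref{wave}) is itself a periodic e.s.\ that does not decay.

\begin{proof}[Proof of Theorem~\ref{thG}]
Let $\nu$ solve (\ref{tar}), and let $[w^-,w^+]$ be the smallest segment containing the $w$-projection of its support. Assume that $w^-<w^+$. We begin with an argument of Serre \cite{Se}. Let $\xi\in(w^-,w^+)$. If $E$ vanishes for $w\le\xi$ and $E'$ vanishes for $w\ge\xi$, then $\langle\nu,E\rangle\wedge\langle\nu,E'\rangle=0$. As $\langle\nu,\eta^\pm_\xi\rangle>0$, all these means, for all such $\xi$, are multiples of a single vector $(1,c)$. By (\ref{pos}), $|c|\le C$.

Put $\ell(E)=\langle\nu,q-c\eta\rangle$. We have shown that $\ell(E[f,\xi])=0$ if $f$ is smooth and vanishes near $\xi$. By approximation $\ell(E[1,\xi])=0$ if $\nu\{w=\xi\}=0$, and then for all $\xi\in(w^-,w^+)$ by continuity. Lemma~\ref{lem1}(c) gives $\ell(S_\xi B_n(\xi))=0$ for all $n$, while $\ell(S_\xi1)=1$. In view of (\ref{S}),
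\begin{equation}\label{kal}
\dist_{C[0,1]}\bigl(1,\ \operatorname{span}\{B_n(\xi):n\ge1\}\bigr)\ge d\qquad\mbox{for }\xi\in(w^-,w^+).
\end{equation}
The number $d>0$ does not depend on $\nu$, and can be chosen the same for all speeds in a $C^1$-neighborhood of any given ones. (If $f$ is regarded as a control in (\ref{ode}), then (\ref{kal}) is a failure of Kalman's rank condition. Higher terms of entropy expansions were used for elasticity in \cite{CLL}.)

We show that a small perturbation destroys (\ref{kal}) for all $\xi\in[0,1]$ at once. Fix $(\lambda_1,\lambda_2)\in\Lambda$ and $n\ge2$. Keep $\lambda_2$, and replace $\lambda_1$ by
$$
\lambda_1^\eps=\lambda_1+\eps^ng^{-1}\sin(w/\eps).
$$
Then $\lambda_1^\eps\to\lambda_1$ in $C^{n-1}(Q)$ and $g^\eps=g+O(\eps^n)$. Differentiation in $z$ costs no power of $\eps$. So the $j$-th derivatives in $w$ of $\lambda_1^\eps$, $g^\eps$ and $L_w^\eps$ are $O(1+\eps^{n-j})$, in the uniform and the operator norm.

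By induction, $B_j^\eps-g^\eps\partial_w^j\lambda_1^\eps$ is a sum of products of $w$-derivatives of $\lambda_1^\eps$, $g^\eps$, $L^\eps_w$. Each product has total order $j$ and at least two differentiated factors. For $j>n$ it is therefore $O(\eps^{n-j+1})$, and
$$
\eps^{j-n}B_j^\eps(\xi)=\sin^{(j)}(\xi/\eps)+O(\eps),\qquad j=n+1,\ n+2,
$$
uniformly on $Q$. Here $\sin^{(j)}$ is the $j$-th derivative of the sine. Consequently
$$
\sum_{j=n+1}^{n+2}\eps^{j-n}\sin^{(j)}(\xi/\eps)B^\eps_j(\xi)=1+O(\eps).
$$
Fix $\eps$ so small that the error is less than $d/2$. For all speeds close enough to $(\lambda_1^\eps,\lambda_2)$ in $\Lambda$, the linear combination with the same coefficients differs from $1$ by less than $d$. For these speeds (\ref{kal}) is impossible.

Since $n$ is arbitrary, the set of speeds for which every solution of (\ref{tar}) lies on a line $w=\mathrm{const}$ has dense interior in $\Lambda$. The same is true for $z$. On the intersection of the two interiors, (\ref{tar}) has only Dirac solutions. We saw that the distribution of any limit wave in Theorem~\ref{thM} solves (\ref{tar}), so for these speeds case (i) holds.
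\end{proof}

For a class of systems that often occurs in applications, the limit profile is unique up to translation.

\begin{theorem}\label{thL}
Suppose that $\partial_w\lambda_1\equiv0$ and that $\partial_z\lambda_2$ does not vanish on $Q$. Then for every periodic e.s.\ there are a profile $v\in L^\infty(\T,\R^2)$ and a function $X(t)=c_1t+o(t)$ such that
$$
U(t,x)-v(x-X(t))\to0\ \mbox{ in }L^1(\T)\ \mbox{ as }t\to+\infty .
$$
\end{theorem}

\begin{proof}
By Theorem~\ref{thM}, $z^-=z^+$ and all limits are traveling waves with speed $c_1$. Since $B_1=0$, both $g\cdot(1,\lambda_1)$ and $wg\cdot(1,\lambda_1)$ are pairs. Let $(\rho,j)$, $(\tilde\rho,\tilde\jmath)$ be their values on $U$, and $\mu,\tilde\mu$ their productions. For $\phi\in C^1(\T)$ put
$$
M=\int_\T\rho\,dx,\qquad Y=\frac1M\int_0^x\rho\,dx',\qquad J(t,\phi)=\int_\T\tilde\rho\,\phi(Y)dx=M\int_\T W\phi\,dy,
$$
where $W$ is defined by $w(U)=W(t,Y)$.

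For mollified fields, let $\theta'=-j(t,0)/M$ and $Z=Y_t+\theta'+j/M$. Then $Z(t,0)=0$ and $Z_x=\mu/M-\rho M'/M^2$, so $|Z|\le2M^{-1}\int_\T|\mu|dx$. Also
$$
\frac d{dt}\int_\T\tilde\rho\,\phi(Y+\theta)dx=\int_\T\Bigl(\tilde\mu\,\phi(Y+\theta)+\phi'(Y+\theta)\Bigl(\tilde\rho Z+\frac{\rho\tilde\jmath-\tilde\rho j}M\Bigr)\Bigr)dx .
$$
The last fraction disappears when the mollification is removed. So for a.e.\ $s<t$ there is $\theta\in\T$ such that, for all $\phi$,
$$
|J(t,\phi(\cdot+\theta))-J(s,\phi)|\le C\|\phi\|_{C^1}(|\mu|+|\tilde\mu|)([s,+\infty)\times\T).
$$
All limit profiles have the same $M$, and by this estimate their functions $W$ differ only by translations. The inverse of $Y$ has derivative $M/g(W(y),z^+)$. Hence all limit profiles are translates of one function $v$.

Choose $X(n)$, $n\in\N$, with $U(n,\cdot)-v(\cdot-X(n))\to0$, and set $X(n+\tau)=X(n)+c_1\tau$ for $0\le\tau<1$. The required convergence follows from (\ref{conv}). It also follows that the distance from $X(n+1)-X(n)-c_1$ to the set of periods of $v$ tends to zero. After adding suitable periods to the numbers $X(n)$, we get $X(t)=c_1t+o(t)$.
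\end{proof}

We finish with the two examples announced in the Introduction. The first one is an explicit analytic instance of the phenomenon found in \cite{GR}. Its wave speed comes from the potential of von Neumann and Wigner \cite{NW}.

\begin{proposition}\label{pro4}
Case (iii) of Theorem~\ref{thM} occurs for an analytic solution of an analytic system in which $\lambda_1$ is not constant on any segment $z=\mathrm{const}$, and $\lambda_2$ is not constant on any segment $w=\mathrm{const}$.
\end{proposition}

\begin{proof}
Take the system $\partial_tu_1=\partial_xu_2$, $\partial_tu_2=\partial_x\sigma(u_1)$, with the stress defined parametrically by
$$
u_1=\int_1^r\frac{ds}{c(s)},\qquad\sigma=\int_1^rc(s)ds,\qquad c(r)=\Bigl(\frac{r-\sin r}{r+\sin r}\Bigr)^2,\quad r>0 .
$$
Here $\sigma'=c^2$, $w=r+u_2$, $z=r-u_2$, $\lambda_1=-c$, $\lambda_2=c$, and the mechanical energy is a strictly convex entropy.

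Let $f(\alpha)=j_0\sin2\pi\alpha$, where $j_0$ is a zero of the Bessel function $J_0$. Then $\int_0^1e^{-if}d\alpha=0$. So $\Gamma_1+i\Gamma_2=e^{if(\alpha)}\int_0^\alpha e^{-if}d\alpha'$ is periodic, and $\Gamma_1'=1-f'\Gamma_2$, $\Gamma_2'=f'\Gamma_1$. Define
$$
\tau(\alpha,r)=\alpha+2\,\frac{\Gamma_1\sin r-\Gamma_2(1+\cos r)}{r-\sin r},\qquad
X(\alpha,r)=\alpha-2\,\frac{\Gamma_1\sin r+\Gamma_2(1-\cos r)}{r+\sin r}.
$$
Differentiation gives
$$
\tau_r=2\,\frac{\Gamma_1(r\cos r-\sin r)+\Gamma_2\,r\sin r}{(r-\sin r)^2},\qquad X_r=-c\tau_r,\qquad X_\alpha=c\tau_\alpha+2f'c\tau_r .
$$
Now set
$$
r=r_0+f(\alpha)+f(\beta),\qquad u_2=f(\alpha)-f(\beta),
$$
$$
t=\tau(\alpha,r)+\tau(\beta,r),\qquad x=X(\alpha,r)-X(\beta,r).
$$
The map $(\alpha,\beta)\mapsto(t,x)$ differs from $(\alpha+\beta,\alpha-\beta)$ by a periodic map whose $C^1$ norm is $O(1/r_0)$. For large $r_0$ it is an analytic diffeomorphism of $\R^2$. The above identities give $x_\alpha=ct_\alpha$ and $x_\beta=-ct_\beta$. As $w=r_0+2f(\alpha)$ and $z=r_0+2f(\beta)$, we get $w_t-cw_x=0$ and $z_t+cz_x=0$. This classical solution has the periods $(t,x)=(1,\pm1)$, and neither $w$ nor $z$ is constant. The function $U(2t,2x)$ is the required periodic e.s.
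\end{proof}

\begin{proposition}\label{pro5}
There exist a system (\ref{sys}) and a periodic e.s.\ whose limits are traveling waves that are not all translates of each other.
\end{proposition}

\begin{proof}
Let $\phi$ be the smooth even convex function with $\phi(0)=0$ and $\phi'(z)=e^{-1/z^2}$ for $z>0$. The function $h(z)=\Im|\phi'(z)|^{1+i}=-e^{-1/z^2}\sin(z^{-2})$ is smooth and even. Consider the system
$$
z_t+(z+\phi(z))_x=0,\qquad u_t+(u-p)_x=0,\qquad\mbox{where }u=p+\tfrac12h(z)p^2,
$$
in a small square $K$ centered at $(u,z)=0$. Its speeds are close to $0$ and $1$, so our assumptions hold. We construct the solution for $t\ge t_0$, with $t_0$ large.

Define $z$ by $\phi'(z)=(x-t-n)/t$ for $|x-t-n|<1/2$, $n\in\Z$. This solution of the first equation consists of rarefaction waves separated by shocks of speed $1$ with states $\pm a(t)$. Put $s=t-x$ and $d(s)=\dist(s,\Z)$. Then $h(z)=H(s,t)\doteq\Im(d(s)/t)^{1+i}$ is continuous. In the variables $(s,t)$ the second equation reads $p_s+(p+Hp^2/2)_t=0$. Its characteristics satisfy
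$$
\frac{dx}{ds}=Hp,\qquad\frac{dp}{ds}=-\frac12H_tp^2,\qquad t=x+s .
$$
We start them from $t=t_0$, $x=y$, $p=\eps\sin2\pi y$.

Write $d^{1+i}=\beta+D'(s)$, where $D$ is periodic and $\beta=2^{-1-i}/(2+i)\ne0$. Let
$$
\Theta(s,t)=\Im\bigl(i\beta t^{-i}+D(s)t^{-1-i}\bigr).
$$
Then $\Theta_s+\Theta_t=H+O(t^{-2})$ and $\Theta_t=O(t^{-1})$. Hence $\tilde x=x-p\Theta$ and $p$ solve a system whose right-hand side is $O(t^{-2})$, together with its derivatives in $(\tilde x,p)$. So $\tilde x$, $p$ and their $y$-derivatives change by $O(1/t_0)$ in total, and $\tilde x,p$ converge uniformly to functions $x_\infty(y)$, $p_\infty(y)$. We take $\eps$ small and then $t_0$ large. Then $p_\infty$ is not constant and $\partial x/\partial y\ge1/2$. The characteristics thus define a Lipschitz periodic solution $p$ for all $t\ge t_0$.

Entropy is produced only on the shocks. A shock carrying the value $p=p_*$ has a viscous profile in $K$, given by
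$$
z'=\phi(z)-\phi(a),\qquad u'=p_*-p(u,z).
$$
Indeed, the first equation connects $a$ to $-a$. Since $p_u$ is close to $1$, the second has a solution that stays within the range of $p_*+h(z)p_*^2/2$, and this solution tends to $p_*+h(a)p_*^2/2$ at both ends. Integration along the profile gives (\ref{entr}) for all convex entropies. So $(u,z)$ is an e.s.

As $t\to+\infty$, we have $z\to0$, and the graph of $u(t,\cdot)$ approaches the curve
$$
y\mapsto\bigl(x_\infty(y)+\theta(t)p_\infty(y),\ p_\infty(y)\bigr),\qquad\theta(t)=\Im(i\beta t^{-i}).
$$
Every number in $[-|\beta|,|\beta|]$ is a limit point of $\theta(t)$. Suppose that two different limit points gave profiles that are translates of each other. Then a nontrivial shear $(x,u)\mapsto(x+\gamma u,u)$, and hence all its iterates, would take the graph of a nonconstant continuous periodic function to a translate of itself. This is impossible, because the image under a large shear is not a graph.
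\end{proof}

\end{document}
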